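\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Hard balls in the thermodynamic limit]{Hard ball systems stay hyperbolic \\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study elastic hard balls on a flat $\nu$-torus ($\nu\ge2$) whose size tends to infinity, at an arbitrary fixed activity. We prove that the proportion of Lyapunov exponents in $[-\vep,\vep]$ tends to zero with $\vep$, uniformly for large volumes. We also prove that, whenever the equilibrium states converge, the Kolmogorov--Sinai entropy per unit volume converges to the space-time entropy of the infinite gas, which is finite and positive. This solves a problem going back to Sinai and Chernov (1982), with no assumption of diluteness. As a corollary, we get Krylov's formula for the entropy of a dilute gas, with the exact constant.
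\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the complete hyperbolicity of hard ball systems persists when the number of balls goes to infinity at a fixed density, and that their entropy per unit volume converges to the entropy of the infinite gas. Both statements hold in every dimension $\nu\ge2$ and at every activity.

Boltzmann's hypothesis was concerned with systems of very many particles, see the discussion in \cite{BGST}. Sinai \cite{Sin63} turned it into a conjecture about a fixed number $N$ of balls on a torus, and proved it for two discs \cite{Sin70}. The local ergodic theorem of Sinai and Chernov \cite{SC87} opened the way to $N>2$. Sim\'anyi and Sz\'asz \cite{SSz99} showed that, for typical masses and radius, all relevant Lyapunov exponents are nonzero. Sim\'anyi removed the exceptional parameters in \cite{Sim02}, and completed the proof of ergodicity in \cite{Sim09} and \cite{Sim13}. These theorems give no control as $N$ grows. They are compatible with a gas in which, say, half of the exponents tend to zero as $N\to\infty$.

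What should happen for large $N$ has long been predicted. Krylov \cite{Kr} argued that a gas of small density $\rho$ produces entropy of order $\log(1/\rho)$ per collision. The coefficient was computed by kinetic theory and tested numerically in \cite{BDPD}. Ruelle \cite{Ru82} proposed the study of the large volume limit of Lyapunov spectra, and for hard discs this limit has been explored in simulations \cite{DPH}. Long waves are expected to produce exponents that tend to zero with the inverse size of the container \cite{EG}. The natural form of complete hyperbolicity in the limit is therefore the absence of an \emph{atom} at zero in the distribution of the exponents, rather than a gap.

On the rigorous side, Sinai \cite{Sin79} expressed the entropy through the curvature of horospheres, and Wojtkowski \cite{W} obtained explicit lower bounds for it. The closest predecessor of our work is the paper \cite{SC82} of Sinai and Chernov. For a dilute gas they bounded the entropy per unit volume from below, and they introduced and estimated the entropy of the infinite gas with respect to space-time translations. As far as we know, the existence of the limiting entropy per unit volume and its equality with the space-time entropy have remained open, even at low density; see Chernov's survey \cite{Ch}. Later Sinai \cite{Sin96} studied the Lyapunov spectrum of particle systems by letting the volume go to infinity before the time. The exponents of the finite systems correspond to the opposite order of limits.

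\begin{rem}
We do not prove the ergodicity of the infinite gas, nor the convergence of the entire distribution of the exponents. We prove that no limit point of this distribution has an atom at zero, and that the normalized sum of the positive exponents converges.
\end{rem}

We use two mechanisms. For the hyperbolicity, we start from the genericity lemma of \cite{Sim02} and the virtual velocity processes of \cite{SSz00} and \cite{Sim13}. We add a local rigidity lemma, which needs neither an induction on $N$ nor a connected collision graph. For the entropy, we write the expansion of a long orbit segment as the determinant of a positive matrix indexed by its collisions. This is a version of Hill's formula, see \cite{BT}. It shows that each collision has only a logarithmic influence, so that space can be cut into boxes.

\section{Formulation of the Theorem and Prerequisites}

The balls have unit mass and unit diameter, and move in $\R^\nu/L\Z^\nu$ or in $\R^\nu$, $\nu\ge2$. A configuration $\omega$ is a set of points $x=(q,v)$ whose centers $q$ are at mutual distances at least $1$. For a collision $e$ of the balls $i$ and $j$, with incoming velocities $v_i,v_j$, we write
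\[
\bn=q_i-q_j,\qquad g=v_i-v_j,\qquad c=|\langle g,\bn\rangle|,\qquad \kappa_e=2|g|^2/c .
\]
The outgoing velocities are $v_i+c\bn$ and $v_j-c\bn$. The collision is \emph{located} at the point of contact.

We normalize the temperature to $1$. Let $M$ be the standard Gaussian measure on $\R^\nu$, and $dx=dq\,M(dv)$. A \emph{Gibbs state} with activity $z>0$ is a probability measure on configurations such that
\begin{equation}\label{GNZ}
\E\sum_{x\in\omega}F(x,\omega\setminus x)=z\int\E\big[F(x,\omega)\,1_{\{\dist(q,\omega)\ge1\}}\big]\,dx
\end{equation}
for all $F\ge0$. On a torus this is the grand canonical ensemble. By iteration, the sum over $k$-tuples of distinct balls satisfies
\begin{equation}\label{corr}
\E\sum F(x_1,\dots,x_k)\le z^k\int F\,dx_1\cdots dx_k .
\end{equation}
The canonical ensemble of $N$ balls also satisfies (\ref{corr}) if $N\le z(L^\nu-Nb)$, where $b$ is the volume of a ball of radius $1$, since at least the volume $L^\nu-Nb$ is available to each center. By an \emph{equilibrium state} we mean a translation invariant Gibbs state or a canonical ensemble, satisfying (\ref{corr}) with a fixed $z$. Constants $C$ depend only on $\nu$ and $z$, and $L$ is always large.

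On a torus the flow $S^t$ is defined almost everywhere and preserves these states. For $\R^\nu$ we use Alexander's theorem \cite{A}: there is a measurable flow $S^t$, defined almost everywhere for each Gibbs state, preserving that state and commuting with translations, whose orbits obey the laws of motion. Collisions are binary and non-tangential, and a bounded region of space-time meets finitely many balls and collisions.

For $N$ balls on a torus put $d=\nu N$. The Lyapunov exponents are $\pm\lambda_i$, where $0\le\lambda_1\le\dots\le\lambda_d$. For an equilibrium state $\mu_L$ on the torus let
\[
H(\mu_L)=\E(\lambda_1+\dots+\lambda_d).
\]
This is the Kolmogorov--Sinai entropy by the Pesin formula for semi-dispersing billiards, see \cite{Ch}; the proofs will not use that fact. For a translation invariant Gibbs state $\mu$ on $\R^\nu$, the \emph{space-time entropy} $h(\mu)$ is the entropy of the action of $\Z^{\nu+1}$ generated by the unit translations and $S^1$. We say that $\mu_L\to\mu$ \emph{locally} if the expectations converge for every bounded measurable function of the configuration in a bounded region.

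\begin{thm}\label{main}
Let $\mu_L$ be equilibrium states on $\R^\nu/L\Z^\nu$, with $L\to\infty$ along some sequence. Assume that they converge locally to a Gibbs state $\mu$ on $\R^\nu$. Then
\begin{enumerate}
\item[(i)] $\displaystyle\lim_{\vep\to0}\ \limsup_{L\to\infty}\ L^{-\nu}\,\E_{\mu_L}\#\{i:\lambda_i\le\vep\}=0$;
\item[(ii)] $\displaystyle\lim_{L\to\infty}L^{-\nu}H(\mu_L)=h(\mu)$, and $0<h(\mu)<\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
By (\ref{corr}), every sequence of grand canonical states with activity $z$ has a locally convergent subsequence, and (\ref{GNZ}) passes to the limit. Hence for these states (i) holds at \emph{every} $z$, with no convergence assumption. The limit in (ii) exists along all $L$ whenever the Gibbs state is unique, in particular for small $z$ \cite{Ru69}.

Canonical ensembles of small density converge locally to this Gibbs state by the equivalence of ensembles, see \cite{G}. For fixed $N$ the exponents do not depend on the total momentum, and they scale as the square root of the internal energy. So the Theorem also covers the systems of small density with zero momentum and energy $\nu N/2$, which are those of the Boltzmann--Sinai Hypothesis.
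\end{rem}

In the rest of this section we collect the tools common to (i) and (ii).

\subsection*{Locality}
In this subsection a motion on a torus is regarded as a periodic motion in $\R^\nu$. Put $\Lambda_r=[-r,r)^\nu$. A collision $e$ is an \emph{ancestor} of $e'$, and $e'$ a \emph{descendant} of $e$, if they are joined by a chain of collisions, increasing in time, in which consecutive members share a ball.

\begin{lm}\label{flux}
In an equilibrium state, the mean sum of a function $\phi(v_i,v_j,\bn)\ge0$ over the collisions in a unit cube during unit time is at most
\[
z^2\int\phi\,c\,d\bn\,M(dv_i)M(dv_j).
\]
The mean number of crossings of a unit piece of a hyperplane during unit time, by centers with speed at least $V\ge0$, is at most $Ce^{-V^2/4}$.
\end{lm}

\begin{proof}
Observe the system at the times in $\vep\Z$. For small $\vep$, a given collision is preceded by an observation at which the two balls are already on their final free flights, and will meet within time $\vep$. The volume element of such relative positions is $c\,d\bn\,dt$, $0<t\le\vep$. Apply (\ref{corr}) at each observation, using stationarity, and let $\vep\to0$ by Fatou's lemma. Crossings are counted in the same way.
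\end{proof}

\begin{df}
Let $n$ be a large integer, $1\le T\le n^{1/10}$, and
\[
V=n^{1/10},\qquad \tau=n^{-1/2},\qquad k_0=3\nu+12 .
\]
A motion is \emph{$n$-regular} if
\begin{enumerate}
\item[(a)] during $[-1,T+1]$ no ball in $\Lambda_{3n}$ has speed above $V$;
\item[(b)] at no time in $\tau\Z\cap[0,T]$ is there a sequence of $k_0+1$ distinct balls in $\Lambda_{3n}$ with consecutive distances at most $1+2V\tau$.
\end{enumerate}
\end{df}

For a set $A$ of collisions put $Y(A)=\sum_{e\in A}(1+\log(1+\kappa_e))$.

\begin{lm}\label{local}
\begin{enumerate}
\item In an equilibrium state the motion is $n$-regular with probability at least $1-Cn^{-4}$.
\item In an $n$-regular motion restricted to $[0,T]$, all ancestors and descendants of a collision in $\Lambda_{2n}$ are located within $n^{2/3}/2$ of it.
\item Two $n$-regular motions that agree in $\Lambda_{2n}$ at time $0$ agree in $\Lambda_n$ during $[0,T]$.
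\item The set $A$ of collisions in a unit cube during unit time satisfies $\E Y(A)^2\le C$.
\item If $\mu_L\to\mu$ locally, then the expectations converge for every bounded measurable function of the motion in $\Lambda_r\times[0,T]$.
\end{enumerate}
\end{lm}

\begin{proof}
A fast ball in $\Lambda_{3n}$ was there at time $-1$, or entered through the boundary, or got its velocity in a collision. So (a) fails with probability at most $Cn^\nu Te^{-V^2/4}$, by Lemma \ref{flux}. In (b) each center lies in a shell of thickness $2V\tau$ around the preceding ball. By (\ref{corr}), (b) fails with probability at most $Cn^{\nu+3/5}n^{-2k_0/5}\le Cn^{-4}$. This proves (1).

At a time in $\tau\Z$, join two balls if their distance is at most $1+2V\tau$. Away from the boundary of $\Lambda_{3n}$, the components of this graph have diameter at most $2k_0$, and they evolve as isolated finite systems during the next time step $\tau$. In one step, therefore, a chain of collisions advances by at most $C$, and a cube in which two motions agree shrinks by at most $C$. There are at most $n^{3/5}+1$ steps, and (2) and (3) follow.

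The same construction recovers the motion in $\Lambda_n\times[0,T]$ from $\omega\cap\Lambda_{2n}$ by a measurable rule that does not depend on the state, except on an event of probability $Cn^{-4}$. This gives (5).

The number of collisions of $k$ isolated balls in $\R^\nu$ is bounded in terms of $k$ \cite{BFK}. Taking $T=1$, we get $\#A\le Cn^{1/2}$ for $n$-regular motions. Hence $\E(\#A)^3\le C$ by (1). Finally,
\[
Y(A)^2\le(\#A)^3+C\sum_{e\in A}(1+\kappa_e),
\]
and the last sum has bounded mean by Lemma \ref{flux}, as $c\kappa_e=2|g|^2$.
\end{proof}

\subsection*{Jacobi fields}
A \emph{scheme} $\Sigma$ on $m$ balls is a finite sequence of pairs of labels, taken up to interchanges of adjacent disjoint pairs. A \emph{$\Sigma$-orbit} on $[0,T]$ is a motion of $m$ balls in $\R^\nu$ in which the collisions of $\Sigma$ take place, non-tangentially and at times in $(0,T)$. Otherwise the balls fly freely and may pass through each other, as in the phantom dynamics of \cite{Sim13}. With $d=\nu m$, the initial points of $\Sigma$-orbits form an open set $U_\Sigma\subset\R^{2d}$, and the orbit depends analytically on its initial point.

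Consider a $\Sigma$-orbit or an orbit on a torus. Each collision acts on the velocity in $\R^d$ by an orthogonal reflection. Let $O(t)$ be the product of the reflections before time $t$, and write a variation of the positions as $\delta q(t)=O(t)u(t)$. Differentiating the collision law gives the standard equation
\begin{equation}\label{jacobi}
\ddot u=\sum_e\delta(t-t_e)K_eu .
\end{equation}
Here $K_e\ge0$ is symmetric. If $e=\{i,j\}$, $w=O(t_e)u$ and $y=w_i-w_j$, then
\begin{equation}\label{K}
\langle K_eu,u\rangle=c\,|\delta\bn|^2,\qquad \delta\bn=y+g\,\delta t_e,\qquad \delta t_e=\langle y,\bn\rangle/c ,
\end{equation}
where $\delta\bn$ and $\delta t_e$ are the variations of the normal and of the collision time. The nonzero eigenvalues of $K_e$ are $\kappa_e=\|K_e\|$ and, with multiplicity $\nu-2$, the number $2c$. The operator $K_e$ depends only on $e$ and its ancestors, and it involves only the coordinates of their balls.

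Define
\[
\cE(u)=\int_0^T|\dot u|^2dt+\sum_e\langle K_eu(t_e),u(t_e)\rangle .
\]
For a solution of (\ref{jacobi}) the function $|u(t)|^2$ is convex, and $\cE(u)=\langle u,\dot u\rangle\big|_0^T$. Define symmetric operators on $\R^d$ by
\[
\langle B_Ta,a\rangle=\min_{u(0)=a}\cE(u),\qquad
\langle\hat B_Ta,a\rangle=\min_{u(0)=a,\ u(T)=0}\cE(u).
\]
The kernel of $B_T$ is the \emph{neutral space} $\cN=\bigcap_e\ker K_e$. We have
\begin{equation}\label{DN}
\hat B_T\ge1/T,\qquad B_T\le\hat B_T\le B_T+1/T .
\end{equation}
Only the last inequality needs a proof. The minimizer $u$ for $B_T$ solves (\ref{jacobi}) with $\dot u(T)=0$, so $|u(t)|\le|a|$. For $\phi=1-t/T$ the field $\phi^2u-u$ vanishes at $0$, so it is $\cE$-orthogonal to $u$. Therefore
\[
\cE(\phi u)=\cE(u,\phi^2u)+\int_0^T\dot\phi^2|u|^2dt\le\cE(u)+|a|^2/T .
\]

For a set $A$ of collisions let $G_A\ge0$ be the block matrix
\[
G_A=\Big(\Gamma(t_e,t_f)\,K_e^{1/2}K_f^{1/2}\Big)_{e,f\in A},\qquad \Gamma(s,t)=\min(s,t)-\frac{st}{T}.
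\]
Put $D(A)=\log\det(I+G_A)$. We write simply $D$ when $A$ consists of all collisions in $(0,T)$.

\begin{lm}\label{hill}
Let $J=\partial q(T)/\partial v(0)$, and let $\hat B(t)$ be the operator $\hat B_{T-t}$ of the orbit segment $[t,T]$. Then
\begin{equation}\label{D}
D=\log|\det J|-d\log T=\int_0^T\Big(\tr\hat B(t)-\frac d{T-t}\Big)dt .
\end{equation}
For every set $A$ of collisions, with complement $A^c$, and for $T\ge2$,
\begin{equation}\label{drop}
0\le D(A)\le D\le D(A)+C\,Y(A^c)\log T .
\end{equation}
\end{lm}

\begin{proof}
Up to an orthogonal factor $J=W(T)$, where
\[
W(t)=tI+\sum_e(t-t_e)_+K_eW(t_e).
\]
Let $K$ be the block diagonal matrix of the $K_e$. Let $P$ have the blocks $(t_e-t_f)_+I$, and let $a$ and $a'$ be the block columns $(t_eI)$ and $((T-t_e)I)$. Then $W(T)=TI+a'^*K(I-PK)^{-1}a$. The matrix $PK$ is strictly triangular, so
\[
\det(W(T)/T)=\det\big(I+(aa'^*/T-P)K\big).
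\]
The blocks of $aa'^*/T-P$ are $\Gamma(t_e,t_f)I$. This is the first equality in (\ref{D}).

Let $\tilde W$ be the matrix solution of (\ref{jacobi}) equal to $(T-t)I$ near $T$. Constancy of the Wronskian gives $\tilde W(0)=W(T)^*$. The columns of $\tilde W$ are minimizers for $\hat B(t)$, so the derivative of $\log|\det\tilde W|$ is $-\tr\hat B(t)$. This gives the second equality.

The Schur complement of $I+G_A$ in the full matrix is at least $I$, so $D(A)\le D$. By Fischer's inequality for positive definite block matrices, $D\le D(A)+\sum_{e\notin A}D(\{e\})$. Finally, $D(\{e\})\le(\nu-1)\log(1+T\kappa_e)$.
\end{proof}

On a torus $B_T$ increases with $T$, and it is bounded by every $\hat B_S$. Its limit $B$ satisfies $B\le\hat B_T\le B+1/T$. Let $\#(B,\vep)$ denote the number of eigenvalues of $B$ in $[0,\vep]$. The first assertion below is Sinai's formula \cite{Sin79}.

\begin{lm}\label{exponents}
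For an equilibrium state on a torus, $H(\mu_L)=\E\tr B$, and
\[
\E\#\{i:\lambda_i\le\vep/2\}\le2\,\E\#(B,\vep).
\]
\end{lm}

\begin{proof}
Oseledets' theorem applies, since $\sum\log(1+\kappa_e)$ over unit time is integrable. The graph $\delta v=-B\delta q$ is an invariant Lagrangian subspace, being the limit of the graphs of $-\hat B_T$. On it $|\delta q|$ does not increase. By recurrence $\|B\|$ is bounded along a sequence of times tending to infinity, so growth rates on the graph can be computed from $\delta q$ alone. Thus the graph lies in the subspace of non-positive exponents. Being Lagrangian, it contains the subspace of negative exponents. Its exponents are therefore $-\lambda_1,\dots,-\lambda_d$.

Let $b_1\le\dots\le b_d$ be the eigenvalues of $B$. In the coordinates $\delta q$, every $k$-dimensional volume on the graph contracts at a rate at least $b_1+\dots+b_k$, with equality for $k=d$. If $\mathcal I$ is the invariant $\sigma$-algebra, Birkhoff's theorem gives
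\[
\lambda_1+\dots+\lambda_k\ge\E[\,b_1+\dots+b_k\mid\mathcal I\,],
\]
with equality for $k=d$. For the invariant number $k=\#\{i:\lambda_i\le\vep/2\}$ we get $k\vep/2\ge\vep\big(k-\E[\#(B,\vep)\mid\mathcal I]\big)$.
\end{proof}

\subsection*{The orbit of a box}
From now on $T$ is a large integer, and
\[
n=T^{10},\qquad \Lambda=\Lambda_n,\qquad \Lambda'=\Lambda_{n-n^{2/3}},\qquad \Lambda''=\Lambda_{n-2n^{2/3}} .
\]
``Regular'' means $n$-regular. Divide $\R^\nu$ into \emph{cells}, which are cubes of side $1/\nu$. A cell contains at most one center. Label the $m\le C|\Lambda|$ balls that are in $\Lambda$ at time $0$ according to a fixed order of the cells.

\begin{df}
Call a collision in $(0,T)$ \emph{internal} if both of its balls have stayed in $\Lambda$ since time $0$. Let $\Sigma^\Box$ consist of the internal collisions all of whose ancestors in $(0,T)$ are internal. The \emph{box orbit} is the $\Sigma^\Box$-orbit of the $m$ balls, with their true initial data. We denote its $B_T$, $\cN$ and $D$ by $B^\Box$, $\cN^\Box$ and $D^\Box$.
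\end{df}

In the box orbit, a ball follows its true path until its first collision outside $\Sigma^\Box$, and then goes straight. If the motion is regular, every collision in $\Lambda'\times(0,T)$ belongs to $\Sigma^\Box$, by Lemma \ref{local}(2) and $VT=n^{1/5}$. Consequently the box orbit and the true motion agree in $\Lambda''$.

On a torus we shall pack $\lfloor L/2n\rfloor^\nu$ disjoint translates of $\Lambda$. Their box orbits involve disjoint sets of balls, and their operators $K_e$ are those of the true orbit. If $A$ is the union of their schemes, then discarding the other terms of $\cE$ gives
\begin{equation}\label{pack}
B\ge\Big(\bigoplus_{\text{boxes}}B^\Box\Big)\oplus0,\qquad D(A)=\sum_{\text{boxes}}D^\Box .
\end{equation}
The zero summand corresponds to the $O(nL^{\nu-1})$ balls outside the boxes.

\section{Proof of the hyperbolicity statement}

We shall show that $\cN^\Box$ has a negligible dimension per ball. The first two lemmas are algebraic.

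Fix a scheme with $U_\Sigma\ne\emptyset$, and a sequence $e_1,\dots,e_r$ representing it. A \emph{virtual process} is a tuple $p=(V_0;\bn_1,\dots,\bn_r)$, where $V_0\in\R^d$ and the $\bn_l$ are arbitrary unit vectors. We put $V_l=R_lV_{l-1}$, where $R_l$ is the reflection of the pair $e_l$ with normal $\bn_l$, and we require $V_l\ne V_{l-1}$. Each $x\in U_\Sigma$ gives a virtual process $p(x)$.

For $w_0\in\R^d$ put $w_l=R_lw_{l-1}$. The \emph{$l$-th constraint} requires, for $e_l=\{i,j\}$, that
\[
(w_{l-1})_i-(w_{l-1})_j=\alpha_l\big((V_{l-1})_i-(V_{l-1})_j\big)
\]
with some number $\alpha_l$, called the \emph{advance}. It does not involve $\bn_l$, and it implies
\begin{equation}\label{advance}
w_l-\alpha_lV_l=w_{l-1}-\alpha_lV_{l-1}.
\end{equation}
Let $\cN_k(p)$ be the space of all $w_0$ satisfying the first $k$ constraints. By (\ref{K}), $\cN_r(p(x))$ is the neutral space of the orbit. Let $\Delta_k=\min_p\dim\cN_k(p)$. We call $p$ \emph{generic} if $\dim\cN_k(p)=\Delta_k$ for all $k$. The constraints are linear equations with coefficients analytic on the connected manifold $\R^d\times(S^{\nu-1})^r$, so the generic processes form an open dense set.

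The next statement is due to Sim\'anyi (\cite[Key Lemma 3.19]{Sim02}, also used in \cite{Sim13}). We include a proof for our setting.

\begin{lm}\label{generic}
For almost every $x\in U_\Sigma$ the process $p(x)$ is generic.
\end{lm}

\begin{proof}
Fix $k$, and let $\Theta(p)=(V_0,V_k)$. Varying $\bn_l$ changes only the relative velocity of the pair $e_l$ in $V_l$, and changes it in an arbitrary direction orthogonal to itself. Varying $V_0$ as well, we find that the orthogonal complement of the image of $d\Theta$ is
\begin{equation}\label{conormal}
\{(-w_0,w_k):\ w_0\in\cN_k(p)\}.
\end{equation}
So $\Theta$ has rank $2d-\dim\cN_k(p)$. The map $x\mapsto\Theta(p(x))$ has the same rank. Indeed, its kernel consists of the solutions of (\ref{jacobi}), for the first $k$ collisions, with $\dot u=0$ at both ends. These are the solutions with $\cE(u)=0$.

Suppose inductively that $\dim\cN_k(p(x))=\Delta_k$ almost everywhere; this is trivial for $k=0$. Take such an $x$. The map $\Theta$ has constant rank near $p(x)$, so it sends a neighborhood $\mathcal W$ of $p(x)$ onto a manifold. The map $\Theta\circ p$ sends every small neighborhood $U'$ of $x$ onto an open subset of that manifold. By density, there are a generic $p'\in\mathcal W$ and an $x'\in U'$ with $\Theta(p')=\Theta(p(x'))$.

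The two processes have the same $V_k$, and also the same space (\ref{conormal}), since it is the normal space of the manifold. These data determine $\cN_{k+1}$. Hence $\dim\cN_{k+1}(p(x'))=\Delta_{k+1}$. Thus the analytic subset of $U_\Sigma$ on which this equality fails is nowhere dense, and so it has measure zero.
\end{proof}

Call $e_k$ \emph{essential} if $\Delta_k<\Delta_{k-1}$. There are at most $d$ essential collisions, however long the scheme is.

\begin{lm}[Local rigidity]\label{rigid}
Let $e_l$ be an ancestor of $e_k$. Assume that no descendant of $e_l$ with index at most $k$ is essential. Then $\alpha_l=\alpha_k$ on $\cN_k(p)$ for every generic $p$.
\end{lm}

\begin{proof}
By passing to a maximal chain from $e_l$ to $e_k$, we may assume that no descendant of $e_l$ is an ancestor of $e_k$. Two balls in $\R^\nu$ cannot collide twice unless one of them has another collision in between. Hence $e_l=\{i,j\}$ and $e_k=\{j,j'\}$ with $j'\ne i$.

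Let $w_0\in\cN_k(p)$. Change $\bn_l$ slightly, keeping $V_0$ and the other normals fixed. The new process $p'$ is still generic. We claim that $w_0\in\cN_s(p')$ for all $s\le k$, by induction on $s$. If $e_s$ is not a descendant of $e_l$, the $s$-th constraint has not changed. If it is a descendant, then $\cN_s(p')=\cN_{s-1}(p')$ by the hypothesis. In particular, the $k$-th constraint holds for every such $p'$.

Let $v_j,v_{j'}$ and $w_j,w_{j'}$ be the components of $V_{k-1}$ and $w_{k-1}$, and put
\[
a=(w_j-\alpha_lv_j)-(w_{j'}-\alpha_lv_{j'}).
\]
The number $\alpha_l$ and the data of $j'$ do not depend on $\bn_l$. By (\ref{advance}), neither does $w_j-\alpha_lv_j$. So $a$ is constant. On the other hand, the $k$-th constraint says that
\[
a=(\alpha_k-\alpha_l)(v_j-v_{j'}).
\]
As $\bn_l$ varies, $v_j-v_{j'}$ runs over an open piece of a sphere, which is not contained in a line. Therefore $a=0$, and $\alpha_k=\alpha_l$.
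\end{proof}

Now let $\mu$ be a translation invariant Gibbs state on $\R^\nu$. The \emph{collision graph} of a time interval has the balls as its vertices, and joins two balls if they collide during the interval.

\begin{lm}\label{infinite}
Almost surely, all components of the collision graph of $(0,\infty)$ are infinite.
\end{lm}

\begin{proof}
A finite component is an isolated finite system, so it has finitely many collisions \cite{BFK}. By stationarity, it suffices to show that no ball is free of collisions during $(0,\infty)$.

If $x=(q,v)\in\omega$ is such a ball, deleting it from the motion produces the motion of $\omega\setminus x$. This follows from Lemma \ref{local}(3): by (\ref{GNZ}) and the Borel--Cantelli lemma, on any fixed time interval both motions are almost surely $n$-regular for all large $n$. Hence $v\in A_q(\omega\setminus x)$, where
\[
A_q(\omega)=\{v:\ \dist(q+tv,S^t\omega)\ge1\text{ for }t=1,2,\dots\}.
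\]
By (\ref{GNZ}), it remains to prove that, for fixed $q$, the set $A_q(\omega)$ is almost surely null.

Equation (\ref{GNZ}) implies that $\omega\ne\emptyset$ almost surely. So the probability that a ball of radius $R$ contains no center tends to $0$ as $R\to\infty$. Fix $v$. By stationarity and Fatou's lemma, almost surely there are an $R$ and infinitely many integers $t$ for which $S^t\omega$ has a center within $R$ of $q+tv$. Each such $t$ gives an open ball of radius $1/t$, centered within $R/t$ of $v$ and disjoint from $A_q(\omega)$. Thus $v$ is not a density point of $A_q(\omega)$. The theorems of Fubini and Lebesgue finish the proof.
\end{proof}

\begin{prp}\label{dimension}
$\E_\mu\dim\cN^\Box=o(|\Lambda|)$ as $T\to\infty$.
\end{prp}

\begin{proof}
Fix an integer $Q$. For a time window $(t,t+s)$ and a ball $i$ we define two quantities in terms of the true infinite motion. Let $N_i\le\infty$ be the size of the component of $i$ in the collision graph of the window. Consider the collisions in the window of all balls within graph distance $Q$ of $i$, together with their descendants in the window. Let $R_i$ be the largest distance of these collisions from $q_i(t)$. It is almost surely finite by Lemma \ref{local}.

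By Lemma \ref{infinite} we can choose $s$, and then $R$, so that
\begin{equation}\label{sR}
\E\sum_{i:\ q_i(t)\in[0,1)^\nu}\Big(\frac1{N_i}+1_{\{R_i>R\}}\Big)\le\frac1Q .
\end{equation}
These choices do not depend on $t$ or $T$.

Number the collisions of $\Sigma^\Box$ chronologically. There are countably many numbered schemes, and the law of $\omega\cap\Lambda$ is absolutely continuous. By Lemma \ref{generic}, the virtual process of the box orbit is almost surely generic.

Fix a window in $[0,T]$. Call a ball of the box orbit \emph{rigid} if all its collisions in the window have the same advance, as a linear functional on $\cN^\Box$. Join two rigid balls if they collide in the window in the box orbit, and leave the other balls isolated. Let $\tilde N_i$ be the size of the component of $i$ in this graph. On a component with at least two balls there is a common advance $\alpha$. By the constraints and (\ref{advance}), the vector $w_i-\alpha v_i$ is the same for all its balls, throughout the window. So on every component a neutral vector at time $t$ is determined by at most $\nu+1$ parameters, and
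\begin{equation}\label{count}
\dim\cN^\Box\le(\nu+1)\sum_{i=1}^m\frac1{\tilde N_i}.
\end{equation}

Suppose that the motion is regular, $T$ is large, and the ball $i$ satisfies
\begin{enumerate}
\item[(a)] $q_i(t)\in\Lambda''$;
\item[(b)] $R_i\le R$;
\item[(c)] no essential collision of the window is located within $R$ of $q_i(t)$.
\end{enumerate}
Then all collisions in the definition of $R_i$ belong to $\Sigma^\Box$, and none is essential. By Lemma \ref{rigid}, all balls within graph distance $Q$ of $i$ are rigid. Hence $\tilde N_i\ge\min(Q,N_i)$.

At most $C|\Lambda|n^{-1/3}$ balls of the box violate (a). An essential collision makes at most $C(R+1)^\nu$ balls violate (c), and there are at most $d\le C|\Lambda|$ essential collisions in the whole of $[0,T]$. Average (\ref{count}) over $\lfloor T/s\rfloor$ disjoint windows, and use (\ref{sR}) and Lemma \ref{local}(1). We obtain
\[
\E\dim\cN^\Box\le C|\Lambda|\Big(\frac1Q+\frac{(R+1)^\nu s}{T}+n^{-1/3}\Big).
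\]
Let $T\to\infty$, and then $Q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The limit state $\mu$ is translation invariant. Given $\eta>0$, choose $T$ with $\E_\mu\dim\cN^\Box<\eta|\Lambda|$. Since $\cN^\Box=\ker B^\Box$, dominated convergence gives an $\vep>0$ with $\E_\mu\#(B^\Box,\vep)<\eta|\Lambda|$. By Lemma \ref{local}(5), the same holds under $\mu_L$ for large $L$. Now (\ref{pack}) and the min-max principle give
\[
\E_{\mu_L}\#(B,\vep)\le\eta L^\nu+CnL^{\nu-1}.
\]
By Lemma \ref{exponents}, $\limsup_L L^{-\nu}\E\#\{i:\lambda_i\le\vep/2\}\le2\eta$.
\end{proof}

\section{Finishing the proof: the entropy}

We compare both entropies with the local quantity
\[
\Phi_T(\mu)=\frac{\E_\mu D^\Box}{T|\Lambda|}.
\]
By (\ref{drop}) with $A=\emptyset$ and Lemma \ref{local}(4), in every equilibrium state
\begin{equation}\label{L2}
\big(\E(D^\Box)^2\big)^{1/2}\le CT|\Lambda|\log T .
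\end{equation}
Together with Lemma \ref{local}(5), this shows that $\Phi_T(\mu_L)\to\Phi_T(\mu)$ for each fixed $T$.

\begin{prp}\label{finite}
For an equilibrium state on a torus with $L\ge8n$,
\[
\big|L^{-\nu}H(\mu_L)-\Phi_T(\mu_L)\big|\le C\Big(\frac1T+\frac nL\Big)\log T .
\]
\end{prp}

\begin{proof}
Apply (\ref{D}) to the orbit of the whole system. By (\ref{DN}), the integrand is nonnegative, and it lies between $\tr B(S^t\omega)-d/(T-t)$ and $\tr B(S^t\omega)$. Use the upper bound on $[0,T]$ and the lower bound on $[0,T-1]$. By Lemma \ref{exponents},
\begin{equation}\label{HD}
(T-1)H(\mu_L)-CL^\nu\log T\le\E D\le TH(\mu_L).
\end{equation}

Take the packing and the set $A$ of (\ref{pack}). A collision outside $A$ is located either outside all the translates of $\Lambda'$, or in a box where the motion is not regular. By Lemma \ref{local}(1),(4) and the Cauchy--Schwarz inequality,
\[
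\E Y(A^c)\le CTL^\nu\big(n^{-1/3}+n/L+n^{-2}\big).
\]
Also $\E D(A)=TL^\nu\Phi_T(\mu_L)(1+O(n/L))$, and $\Phi_T(\mu_L)\le C\log T$. Insert these estimates into (\ref{drop}) and (\ref{HD}).
\end{proof}

It remains to prove a Pesin formula for the infinite gas, namely $\Phi_T(\mu)\to h(\mu)$. We do this for every translation invariant Gibbs state $\mu$. Shannon entropy is denoted by $\Ent$. Errors of order $|\Lambda|\log n$ are harmless, since they are $o(T|\Lambda|)$. In other words, we may lose a power of $n$ for each ball.

The following uniqueness statement reflects the non-positive curvature behind semi-dispersing billiards, cf.\ \cite{BFK}.

\begin{lm}\label{inject}
The map $x\mapsto(q(0),q(T))$ is injective on $U_\Sigma$. Its Jacobian has absolute value $T^de^{D}$.
\end{lm}

\begin{proof}
The Jacobian is given by (\ref{D}). Take two $\Sigma$-orbits with the same endpoints. Interpolate linearly, with parameter $\theta\in[0,1]$, the time of each collision and the positions of its two balls. Let
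\[
\mathcal A(\theta)=\sum\frac{|\Delta q|^2}{2\Delta t},
\]
where the sum runs over the free flights of the individual balls. Each term is convex in $\theta$, and it is affine only if its velocity $\Delta q/\Delta t$ is constant. The collision law and the conservation of energy give
\[
\mathcal A'(0)=\sum_ec_e\big(1-\langle\bn_e,\bn_e'\rangle\big)\ge0,
\]
where $\bn_e$ and $\bn'_e$ are the normals in the two orbits. Symmetrically, $\mathcal A'(1)\le0$. Hence $\mathcal A$ is constant, every term is affine, and the initial velocities agree.
\end{proof}

\begin{prp}\label{lower}
$\limsup_T\Phi_T(\mu)$ is finite and at most $h(\mu)$.
\end{prp}

\begin{proof}
The \emph{record} of a cell states whether it is occupied at time $0$, and lists in chronological order the following events during $[0,1)$: a center arrives from another cell; a center leaves for another cell; the ball in the cell collides with a ball in another cell. In each case the other cell is named. A record is a word in a finite alphabet, and its mean length is finite by Lemma \ref{flux}. So the records of the cells in $[0,1)^\nu$ form a countable partition $\xi$ of finite entropy.

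Let $\xi_T$ be the join of the translates of $\xi$ by the lattice points of $\Lambda\times[0,T)$. It determines $m$ and $\Sigma^\Box$. Indeed, the $k$-th event involving two given cells in the list of one of them is the $k$-th such event in the list of the other. Thus we can follow each ball, and identify its collisions, until it leaves $\Lambda$. Therefore $\Ent(\Sigma^\Box)\le\Ent(\xi_T)$.

Let $D'=D^\Box$ for regular motions, and $D'=0$ otherwise. By (\ref{corr}), the initial data of the $m$ balls have density at most $z^m$ with respect to Lebesgue measure. For a regular motion both endpoints of the box orbit lie in $\Lambda_{2n}^m$. By Lemma \ref{inject}, for every $\Sigma$,
\[
\E\big[e^{D'};\ \Sigma^\Box=\Sigma\big]\le1+z^mT^{-d}(4n)^{2d}\le e^{C|\Lambda|\log n}.
\]
By Jensen's inequality,
\[
\E[D'\mid\Sigma^\Box=\Sigma]\le-\log\mu(\Sigma^\Box=\Sigma)+C|\Lambda|\log n .
\]
Hence $\E D'\le\Ent(\xi_T)+C|\Lambda|\log n$. By (\ref{L2}) and Lemma \ref{local}(1), $\E(D^\Box-D')=o(T|\Lambda|)$. Finally, $\Ent(\xi_T)/(T|\Lambda|)$ converges to a limit that is at most $\min(\Ent(\xi),h(\mu))$.
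\end{proof}

\begin{prp}\label{upper}
$h(\mu)\le\liminf_T\Phi_T(\mu)$.
\end{prp}

\begin{proof}
Let $\zeta_j$ be the finite partition given by the occupation numbers of the dyadic cubes of side $2^{-j}$ in $[-j,j)^{2\nu}$, in the $(q,v)$-space. These partitions increase to the full $\sigma$-algebra, so it suffices to bound the space-time entropy of each of them. Fix $j$. The \emph{name} of $\omega$ is its atom in the join of the translates of $\zeta_j$ by the lattice points $(a,t)$ with $a+\Lambda_{j+1}\subset\Lambda''$ and $0\le t<T$. There are $(1+o(1))T|\Lambda|$ such points. We have to show that
\begin{equation}\label{goal}
\Ent(\text{name})\le\E D^\Box+o(T|\Lambda|).
\end{equation}
We shall assign disjoint sets of controlled volume to distinct names.

\emph{Step 1. Staying away from singularities.} Put $\delta=n^{-2\nu-4}$. A pair of balls in $\Lambda_{3n}$ is \emph{close} if its distance is at most $1+4V\delta$. Call $\omega$ \emph{good} if its motion is regular and the following conditions hold.
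\begin{enumerate}
\item[(G1)] At each time in $\delta\Z\cap[-1,T+1]$ there is at most one close pair, and its distance is changing at a speed at least $\delta^{1/2}$.
\item[(G2)] At the times $0,1,\dots,T$ there is no close pair, and no position or velocity coordinate of a ball in $\Lambda_{3n}$ is within $\delta$ of $2^{-j}\Z$.
\end{enumerate}
At a fixed time, by (\ref{corr}), two close pairs occur with probability at most $Cn^{2\nu}(V\delta)^2$, and a slow close pair with probability at most $Cn^\nu V\delta^{3/2}$. Condition (G2) fails with probability at most $C_jTn^\nu V\delta$. Summing over the times, we see that $\omega$ is good with probability at least $1-C_j/n$.

Let $\omega$ be good, and consider the true motion in $\Lambda_{2n}$ during $[0,T]$. Any two collisions are more than $\delta$ apart in time, for otherwise two pairs would be close at a nearby time in $\delta\Z$. Similarly, collisions are more than $\delta$ away from integer times.

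Suppose that two balls are within $1+\delta^2$ at time $t$. Then they are close at the preceding time in $\delta\Z$, and neither meets a third ball during $[t-\delta,t+\delta]$. The absolute value of their radial velocity changes at a rate at most $4V^2$, so it stays above $\delta^{1/2}/2$ on this interval. We conclude that
\begin{enumerate}
\item[(G3)] $c_e\ge\delta$ for each collision, and two balls that are within $1+\delta^2$ at time $t$ collide within $\delta/10$ of $t$.
\end{enumerate}

\emph{Step 2. Moving the endpoints.} Let $x$ be the initial point of the box orbit of a good $\omega$, and let $\Sigma=\Sigma^\Box$. Let $\mathcal O(\omega)$ be the set of $x'\in U_\Sigma$ whose endpoints $(q(0),q(T))$ differ from those of $x$ by less than $\vep=n^{-A}$ in each coordinate. Here $A$ is a large constant depending only on $\nu$. We claim that
\begin{enumerate}
\item[(a)] all such endpoints are attained;
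\item[(b)] for $x'\in\mathcal O(\omega)$ the collision times, the normals, the velocities on corresponding flights and the positions at every time differ from those of $x$ by less than $\delta^3$;
\item[(c)] $|D(x')-D(x)|\le1$ on $\mathcal O(\omega)$.
\end{enumerate}

Move the endpoints along a segment, parametrized by $[0,1]$. By the inverse function theorem the $\Sigma$-orbit can be continued locally. As long as (b) holds, the time gaps and the numbers $c_e$ are at least $\delta/2$, so the orbit does not degenerate. Its derivative along the segment is a solution $u$ of (\ref{jacobi}), and the convexity of $|u|^2$ gives $|u(t)|\le\sqrt d\,\vep$ on all of $[0,T]$. Since $u$ is linear between collisions, $|\dot u|\le4\sqrt d\,\vep/\delta$. By (\ref{K}), the derivatives of the collision times and normals are at most $CV\sqrt d\,\vep/\delta$. For $\vep\le\delta^5$ all these bounds are below $\delta^3/2$. So the continuation reaches the end of the segment. Together with Lemma \ref{inject}, this proves (a) and (b).

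There are at most $T/\delta$ collisions. Hence the norms of the $K_e$ and the size of the matrix $G$ defining $D$ are at most $n^{C_0}$. By the bounds above, the products of reflections, the $K_e$ and the $t_e$ change by at most $n^{C_0}\vep$. Here $C_0$ depends only on $\nu$. For positive semidefinite matrices we have $\|K^{1/2}-K'^{1/2}\|\le\|K-K'\|^{1/2}$, and
\[
|\log\det(I+G)-\log\det(I+G')|\le(\text{size of }G)\,\|G-G'\|.
\]
This proves (c) for large $A$.

By (a), (c) and Lemma \ref{inject},
\begin{equation}\label{volume}
\operatorname{vol}\mathcal O(\omega)\ge(2\vep)^{2d}T^{-d}e^{-D^\Box-1},\qquad \mathcal O(\omega)\subset[-2n,2n]^{2d}.
\end{equation}

\emph{Step 3. Disjointness.} Let $k_i$ be the number of collisions of the ball $i$ in $\Sigma$, and $k=(k_1,\dots,k_m)$. Consider the following rule of motion. The ball $i$ is \emph{active} until it has had $k_i$ collisions. Active balls collide elastically whenever they touch, and the other balls are transparent. Given $k$ and the initial point, there is at most one motion with binary collisions that obeys this rule.

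We claim that the $\Sigma$-orbit of each $x'\in\mathcal O(\omega)$ obeys it. Suppose that in this orbit two active balls $i$ and $i'$ are at distance at most $1$ at time $t$. By (b), $t$ is at most $\delta^3$ later than the last collision of $i$ in the box orbit, and the same holds for $i'$. True collisions are more than $\delta$ apart, so in the box orbit both balls are still on their true paths at time $t$. Their true distance is thus at most $1+\delta^2$. By (G3), they have a true collision $e$ within $\delta/10$ of $t$.

Again by the separation of collisions, $e$ is not later than the last collision of $i$ in $\Sigma$. Since $\Sigma$ contains the ancestors of its members, $e\in\Sigma$. In the orbit of $x'$, the two balls fly freely for a time $\delta/2$ on each side of $e$, and there their distance exceeds $1$. Therefore $t$ is exactly the time of $e$ in this orbit, which proves the claim.

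Now let $\omega$ and $\tilde\omega$ be good, with the same $m$ and $k$. Suppose that $\mathcal O(\omega)$ and $\mathcal O(\tilde\omega)$ intersect. By the claim, both box orbits are within $\delta^3$ of one and the same motion at the integer times, in positions and in velocities. In $\Lambda''$ they agree with the true motions. By (G2), $\omega$ and $\tilde\omega$ have the same name.

\emph{Step 4. Counting.} By Step 3 and (\ref{volume}), the good configurations with given $m$, $k$ and $\lceil D^\Box\rceil=\ell$ have at most $\exp(\ell+C|\Lambda|\log n)$ names. For good configurations the $k_i$ and $\ell$ are bounded by a power of $n$, so the triple $(m,k,\ell)$ takes at most $\exp(C|\Lambda|\log n)$ values. The total number of names is at most $\exp(C_jT|\Lambda|)$. Conditioning on whether $\omega$ is good, and then on the triple, we get
\[
\Ent(\text{name})\le\E D^\Box+C|\Lambda|\log n+C_jT|\Lambda|/n .
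\]
This is (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Propositions \ref{lower} and \ref{upper}, $\Phi_T(\mu)\to h(\mu)<\infty$. In Proposition \ref{finite} let first $L\to\infty$, and then $T\to\infty$. This gives $L^{-\nu}H(\mu_L)\to h(\mu)$.

The mean density $L^{-\nu}\E N$ tends to the density $\rho>0$ of $\mu$. By part (i), there is an $\vep>0$ such that, for large $L$, the mean number of exponents above $\vep$ is at least $\nu\rho L^\nu/2$. Hence $h(\mu)\ge\vep\nu\rho/2>0$.
\end{proof}

\section{Proof of Krylov's formula \\ for dilute hard ball systems}

\begin{cor}
Let $\mu$ be the Gibbs state of small activity $z$, and let $\rho$ be its density. As $\rho\to0$, the limiting entropy per particle is
\[
\frac{h(\mu)}\rho=\frac{\nu-1}2\,f\log\frac1\rho+O(f),\qquad f=\frac{|S^{\nu-1}|}{\sqrt\pi}\,\rho .
\]
\end{cor}

Here $f$ is Boltzmann's collision frequency of one ball. Thus, to leading order, every collision produces the entropy $(\nu-1)\log(1/\rho)$, as predicted in \cite{BDPD}.

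\begin{proof}
We estimate $H(\mu_L)=\E\tr B$ for the grand canonical state with $z\le1/4$ and $L\ge1/z$. In this proof the constants depend only on $\nu$.

Let $\gamma$ be a deterministic, piecewise linear path on $[0,s]$, with speed at most $W$. A \emph{hit} is an arrival of a center at distance $1$ from $\gamma$, from the outside. Counting as in Lemma \ref{flux}, we get
\begin{equation}\label{hit}
\E\#\{\text{hits}\}\le Czs(1+W).
\end{equation}
Repeat this count for hits by balls that have had a collision since time $0$. At the observation preceding such a hit, remove the ball $(q,v)$ by (\ref{GNZ}). In reversed time, its straight path is hit by the remaining gas within time $s$. By (\ref{hit}) this has probability at most $Czs(1+|v|)$. Therefore
\begin{equation}\label{hit2}
\E\#\{\text{hits by balls that have already collided}\}\le Cz^2s^2(1+W).
\end{equation}

Call two balls a \emph{couple} if the first collision of each is with the other, at a time $t<1/z$. For the balls of a couple, let $r_i$ be the first time at which one of the two has a further collision. For any other ball, let $r_i$ be the time of its first collision. In both cases truncate $r_i$ at $1/z$.

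The operator $B_r$ of an isolated couple is $K(I+tK)^{-1}$, where $K$ is the operator of its collision. For a free ball it is $0$. Discarding the other terms of $\cE$ bounds $B$ from below by the direct sum of these operators. For an upper bound, use on each couple and each remaining ball the minimizer of $\hat B_{r_i}$, extended by zero, and apply (\ref{DN}). We obtain
\begin{equation}\label{couples}
0\le\tr B-\sum_{\text{couples}}\psi\le\nu\sum_i\frac1{r_i},\qquad \psi=\sum_{l=1}^{\nu-1}\frac{\kappa^{(l)}}{1+t\kappa^{(l)}},
\end{equation}
where the $\kappa^{(l)}$ are the nonzero eigenvalues of $K$.

We claim that, for $s\le1/z$,
\[
\E\#\{i:r_i<s\}\le Cz^3s^2L^\nu .
\]
A ball with $r_i<s$ that is not in a couple is first hit by a ball that has already collided. Remove it by (\ref{GNZ}), and apply (\ref{hit2}) to its straight path. For a couple, remove both balls. Their collision before time $s$ contributes a factor of order $z^2sL^\nu$, and a hit on one of their two paths contributes a factor of order $zs$, by (\ref{hit}). The polynomial velocity factors are integrable. Finally, a second collision of the same two balls around the torus requires $|g|s\ge L-2$, and contributes at most $Cz^2s^2L^{\nu-1}$. This proves the claim. Hence
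\[
\E\sum_i\frac1{r_i}\le z\,\E N+\int_0^{1/z}\frac{Cz^3s^2L^\nu}{s^2}\,ds\le Cz^2L^\nu .
\]

For the main term of (\ref{couples}), apply (\ref{GNZ}) twice, and write the initial relative position as $\bn-tg$:
\[
\E\sum_{\text{couples}}\psi=\frac{z^2L^\nu}2\iint M(dv)M(dv')\int_{\langle g,\bn\rangle<0}c\,d\bn\int_0^{1/z}\psi\,p\,dt .
\]
Here $p$ is the probability that the two balls can be inserted, and that they touch neither the gas nor each other before time $t$. By (\ref{corr}), (\ref{hit}) and $L\ge1/z$,
\[
0\le1-p\le Cz+Czt(1+|v|+|v'|).
\]
We have $t\psi\le\nu-1$, and
\[
\int_0^{1/z}\psi\,dt=(\nu-1)\log\frac1z+\sum_l\log(z+\kappa^{(l)}).
\]
The last sum is integrable against $c\,d\bn\,M(dv)M(dv')$, uniformly in $z$. For fixed $\bn$, the variable $\langle g,\bn\rangle$ is Gaussian with variance $2$, so its negative part has mean $1/\sqrt\pi$. Altogether,
\[
L^{-\nu}H(\mu_L)=\frac{(\nu-1)|S^{\nu-1}|}{2\sqrt\pi}\,z^2\log\frac1z+O(z^2),
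\]
uniformly in $L\ge1/z$. By the Theorem, the left side tends to $h(\mu)$. By (\ref{GNZ}) and (\ref{corr}), $\rho=z+O(z^2)$, and the formula follows.
\end{proof}

\end{document}
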